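\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\CA}{\mathcal A}\newcommand{\CC}{\mathcal C}\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}\newcommand{\CH}{\mathcal H}\newcommand{\CM}{\mathcal M}
\newcommand{\CT}{\mathcal T}\newcommand{\eps}{\varepsilon}\newcommand{\one}{\mathbf 1}
\newcommand{\BL}{\mathbf\Lambda}\newcommand{\BS}{\mathbf\Sigma}
\newcommand{\ba}{{\bar\alpha}}\newcommand{\bn}{\bar n}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
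\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{The golden L\'evy limit of discrete coupled KPZ equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a family of lattice discretizations of two coupled stochastic Burgers equations with different velocities, in which each component is driven by the square of the other one and not by its own. The mesh and the coupling constants are fixed and arbitrary. We prove that, under the scaling with dynamical exponent $z=(1+\sqrt5)/2$, each component converges to a Gaussian process whose correlation function is a maximally asymmetric $z$-stable density. The limit is explicit and independent of the discretization. This establishes the golden L\'evy scaling limit predicted by nonlinear fluctuating hydrodynamics, and shows that mode-coupling theory is asymptotically exact for these models.
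\end{abstract}

\tableofcontents

\section{Introduction}

According to nonlinear fluctuating hydrodynamics \cite{vB12,Spo14}, a one-dimensional system with several conservation laws is described at large scales by the coupled stochastic Burgers equations
\begin{equation}\label{e:SBE}
\partial_tu_\alpha+c_\alpha\partial_xu_\alpha=\partial_x^2u_\alpha+\sum_{\beta,\gamma}G_{\alpha\beta\gamma}\,\partial_x(u_\beta u_\gamma)+\sqrt2\,\partial_x\xi_\alpha\;,
\end{equation}
the spatial derivative of a system of KPZ equations. Here the $\xi_\alpha$ are independent space-time white noises, the $c_\alpha$ are distinct velocities, and the tensor $G$ is symmetric, so that spatial white noise is invariant.

A component with $G_{\alpha\alpha\alpha}\ne0$ is expected to have the KPZ exponent $3/2$. Spohn and Stoltz \cite{SS15} and Popkov, Schmidt and Sch\"utz \cite{PSS15} found another possibility. If two components have no self-coupling and each is driven by the square of the other, then both should have the golden ratio as dynamical exponent, and their correlation peaks should be maximally asymmetric stable densities. This \emph{golden L\'evy class} is the limit point of the Fibonacci family of universality classes \cite{PSSS15}. The prediction is supported by simulations, but it rests on the mode-coupling approximation, in which a four-point function is replaced by a product of two-point functions.

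Most rigorous work on discrete versions of \eqref{e:SBE} concerns weak nonlinearities. For one component, Gubinelli and Perkowski \cite{GP17} and Cannizzaro and Matetski \cite{CM18} proved that general discretizations, in space and in space-time respectively, converge to the continuous equation as the mesh is removed. In lattice units this sends the coupling to zero and keeps the time scale diffusive. In the same regime, Cannizzaro, Gon\c calves, Misturini and Occelli \cite{CGMO} showed for a particle system that modes with different velocities decouple. The golden class is produced by the very interaction that disappears in such limits.

Here we keep the mesh and the coupling fixed, and determine the large-scale limit. We take $\alpha\in\{1,2\}$, write $\ba$ for the other index, and let $G$ be the symmetric tensor with
\[
G_{111}=G_{222}=0\;,\qquad G_{122}=g_1\;,\qquad G_{211}=g_2\;.
\]
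The equation on $\Z$ is
\begin{equation}\label{e:model}
\partial_tu_\alpha+\tfrac12c_\alpha(D-D^*)u_\alpha=-D^*Du_\alpha+\sum_{\beta,\gamma}G_{\alpha\beta\gamma}\,DB(u_\beta,u_\gamma)+\sqrt2\,D\xi_\alpha\;,
\end{equation}
where the $\xi_\alpha(\cdot,x)$ are independent white noises in time. The discrete derivative $D$ and the twisted product $B$ are of the type used in \cite{CM18}, subject to the condition that i.i.d.\ standard Gaussian variables be invariant (Section~\ref{s:setting}). We study the stationary solution with this law, which is constructed in Appendix~\ref{s:app}, through
\[
C_\alpha(k,t)=\sum_{x\in\Z}e^{-ikx}\,\E[u_\alpha(t,x)u_\alpha(0,0)]\;,\qquad
X^\eps_\alpha(t,\varphi)=\eps^{1/2}\sum_{x\in\Z}\varphi(\eps x-c_\alpha\eps^{1-z}t)\,u_\alpha(\eps^{-z}t,x)\;.
\]
Throughout, $z=(1+\sqrt5)/2$. With $v_\alpha=c_\ba-c_\alpha$, define
\begin{equation}\label{e:Lambda}
\Lambda_\alpha(k)=\lambda_\alpha|k|^z\Big(1+i\sgn(v_\alpha k)\tan\frac{\pi z}2\Big)\;,\qquad
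\lambda_\alpha=\frac{|g_\alpha|^{2z}}{2g_\ba^2}\Big(\frac{2|c_1-c_2|^{z-2}}{z\sin(\pi z/2)}\Big)^{z-1}\;.
\end{equation}
Then $e^{-t\Lambda_\alpha}$ is the Fourier transform of a maximally asymmetric $z$-stable density. Our main result is proved in Section~\ref{s:conv}.

\begin{theorem}\label{t:main}
Let $c_1\ne c_2$ and $g_1g_2\ne0$, and let $D$ and $B$ satisfy Assumptions~\ref{a:D} and~\ref{a:B}. For each $\alpha\in\{1,2\}$ the following holds as $\eps\to0$.
\begin{enumerate}
\item For every $k\neq0$, locally uniformly in $t\ge0$,
\[
e^{ic_\alpha k\eps^{1-z}t}\,C_\alpha(\eps k,\eps^{-z}t)\longrightarrow e^{-t\Lambda_\alpha(k)}\;.
\]
\item The finite-dimensional distributions of $(X^\eps_\alpha(t,\varphi):t\ge0,\ \varphi\in C_c^\infty(\R))$ converge, with all moments, to those of the stationary centred Gaussian process $X_\alpha$ with
\[
\E[X_\alpha(t,\varphi)X_\alpha(0,\varphi')]=\frac1{2\pi}\int_\R\overline{\hat\varphi(k)}\,\hat\varphi'(k)\,e^{-t\Lambda_\alpha(k)}\,dk\;,\qquad \hat\varphi(k)=\int e^{-ikx}\varphi(x)\,dx\;.
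\]
\end{enumerate}
\end{theorem}

No smallness of $g_1,g_2$ is required, and $D$ and $B$ leave no trace in the limit. The constants in \eqref{e:Lambda} are those of mode-coupling theory \cite{SS15,PSSS15}. Indeed, from $\int_0^\infty(w+bp^z)^{-1}dp=w^{1/z-1}b^{-1/z}\pi/(z\sin(\pi/z))$ and $1/z=z-1$ one checks that
\begin{equation}\label{e:MCT}
\Lambda_\alpha(k)=\frac{g_\alpha^2k^2}{\pi}\int_\R\frac{dp}{iv_\alpha k+2\lambda_\ba|p|^z}\;.
\end{equation}
The theorem describes each component separately; we do not address their joint law.

\begin{remark}
The main example is the Zabusky, or Sasamoto--Spohn, discretization \cite{ZK65,SS09}. It has $D\phi(x)=\phi(x)-\phi(x-1)$, and $B$ is the symmetric bilinear map with
\[
B(\phi,\phi)(x)=\tfrac13\big(\phi(x)^2+\phi(x)\phi(x+1)+\phi(x+1)^2\big)\;.
\]
We keep time continuous because the explicit scheme of \cite{CM18} does not preserve the Gaussian measure.
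\end{remark}

The proof has four main ingredients.

\begin{itemize}
\item In the Wiener chaos expansion, a mode of momentum $k$ relaxes by splitting into two modes of the other type, of momentum about $|k|^{1/z}$. One of these splits again, and so on. These splittings form a tree, on which the generator can be inverted thanks to \eqref{e:MCT}. After about $\log\log(1/|k|)$ steps the cascade reaches the lattice scale, where nothing is small. To find the limit we must understand what comes back from there.

\item What comes back could lie in a very high chaos, where the tree is a poor approximation. We exclude this by an enhanced dissipation estimate which is uniform in the order of the chaos. Here we use that the dynamics is Markovian, hence contracts $L^4$, which bounds the amplitude of the field independently of the chaos.

\item What comes back could also contain new modes of small momentum. A counting argument shows that creating one takes at least $\exp(c\sqrt{\log(1/|k|)})$ steps. For this reason all other losses must be kept well below this size.

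\item As a result, different slow modes relax independently of each other, and the true relaxation rates satisfy the mode-coupling equation up to a vanishing error. That equation forgets its data at the lattice scale.
\end{itemize}

We finish with some further related work. Stable scaling limits have been proved for harmonic chains with conservative noise \cite{JKO15,BGJ16}, where the equations for correlations close. For models where they do not, the analysis of the resolvent chaos by chaos was used in \cite{LQSY04} to prove superdiffusivity. Replacing the effect of higher chaoses by a self-consistent diagonal operator is an idea of Cannizzaro, Erhard and Toninelli \cite{CET23}. It has led to Gaussian limits at fixed coupling in the critical dimension two \cite{CMT25,CKM26}, where the correction to diffusion is logarithmic, and our tree operator is a variant of it. We also borrow weights in the number operator from \cite{GP20}, the use of a forward and a backward corrector from the It\^o trick of \cite{GJ13}, and cutoffs in a graph distance from the Combes--Thomas method \cite{CT73}. The counting argument is in the spirit of those for the East model \cite{CDG01}.

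\paragraph{Plan of the paper.} Section~\ref{s:Fock} describes the generator in Fock space and bounds its matrix elements. Section~\ref{s:res} states the main intermediate results. They are proved in Section~\ref{s:tree} (a priori bounds), Section~\ref{s:trunc} (truncation of the chaos expansion) and Section~\ref{s:mct} (the mode-coupling equation). Theorem~\ref{t:main} is deduced in Section~\ref{s:conv}.

\subsection*{Scales and conventions}

Constants $C,c>0$, and those implicit in $\lesssim$ and $\asymp$, depend on the model and may change from line to line. The norm $\|\cdot\|$ is that of $L^2$ of the invariant measure. In Sections~\ref{s:Fock}--\ref{s:mct}, $k$ is a small nonzero momentum and
\[
\ell=\log(1/|k|)\;,\qquad N=\lceil e^{(\log\ell)^3}\rceil\;,\qquad \eta=e^{-c\sqrt\ell}\;.
\]
We work on the ring $\Z/M\Z$ with $e^{10\ell}\le M\le e^{100\ell}$, so that every dyadic decomposition below has $O(\ell)$ terms. We write $a\prec b$ if $a\le e^{C(\log\ell)^4}b$. Such a factor can be absorbed in $\eta$ by decreasing $c$. A quantity is \emph{negligible} if it is $O(e^{-c\ell^2})$. Numerical inequalities between exponents follow from $1.618<z<1.6181$.

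\section{Elements of Fock space analysis}\label{s:Fock}

\subsection{The discrete setting}\label{s:setting}

\begin{assumption}\label{a:D}
$D\phi(x)=\sum_yd_y\phi(x+y)$ with finitely many nonzero real coefficients. The symbol $d(q)=\sum_yd_ye^{iqy}$ satisfies $d(q)=iq+O(q^2)$ and has no other zero in $[-\pi,\pi]$.
\end{assumption}

\begin{assumption}\label{a:B}
$B(\phi,\psi)(x)=\sum_{y,y'}b_{y,y'}\phi(x+y)\psi(x+y')$, where $b$ is real, symmetric, finitely supported and has sum $1$. Moreover $\sum_x\phi(x)\,DB(\phi,\phi)(x)=0$ for every finitely supported $\phi$.
\end{assumption}

Put $\tau=\Im d$ and $V(p,p')=d(p+p')\sum b_{y,y'}e^{i(py+p'y')}$. Then $\tau$ is odd, $\tau'(q)=1+O(q^2)$, and
\begin{equation}\label{e:cyc}
V(k_1,k_2)+V(k_2,k_3)+V(k_3,k_1)=0\qquad\text{if }k_1+k_2+k_3=0\;.
\end{equation}
By \eqref{e:cyc}, on the ring the terms of \eqref{e:model} containing $c$ and $G$ form a vector field which is tangent to spheres and divergence free. Hence solutions are global and the standard Gaussian measure is invariant. The adjoint of the generator $L$ is obtained by changing the signs of $c$ and $G$, and polynomials belong to the domains of $L$ and $L^*$.

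A \emph{particle} $a=(\alpha,q)$ has a type $\alpha$ and a momentum $q\in\frac{2\pi}M\Z$ modulo $2\pi$, represented in $(-\pi,\pi]$. Let $\hat u_\alpha(q)=M^{-1/2}\sum_xe^{-iqx}u_\alpha(x)$ and let $\partial_a$ be the derivative in this variable, so that $\hat u_\alpha(q)=\partial^*_{\alpha,q}+\partial_{\alpha,-q}$. A \emph{state} $s$ is a finite multiset of particles. The normalized Wick monomials $e_s$ form an orthonormal basis, and $f(s)$ denotes the coefficient of $e_s$ in $f$. The Wick product is denoted by $\diamond$.

Given $\zeta$ with $\Re\zeta>0$ and $|\Im\zeta|\le1$, let $n(s)$ be the number of particles of $s$ (its \emph{degree}) and
\[
S=\sum_{(\alpha,q)\in s}|d(q)|^2\;,\quad \Omega=\Im\zeta+\sum_{(\alpha,q)\in s}c_\alpha\tau(q)\;,\quad\kappa=\sqrt S\;,\quad\Gamma=\kappa^z\;,\quad W=\Gamma+|\Omega|\;.
\]
We write $S_r$ for the part of the first sum with $|q|\le r$. Functions of the state act as diagonal operators. Then
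\begin{equation}\label{e:gen}
\begin{gathered}
\zeta-L=\Re\zeta+S+H\;,\qquad H=i\Omega-A\;,\qquad A=A_+-A_+^*\;,\\
A_+=M^{-1/2}\sum G_{\alpha\beta\gamma}V(p,p')\,\partial^*_{\beta,p}\partial^*_{\gamma,p'}\partial_{\alpha,p+p'}\;.
\end{gathered}
\end{equation}
Indeed, the nonlinear part $A$ of $L$ is given by the last sum with $\hat u_\beta(p)\hat u_\gamma(p')$ in place of the two creation operators, and it is antisymmetric. All these operators preserve the total momentum. We set $\|f\|_\pm=\|W^{\pm1/2}f\|$. For a particle $a=(\alpha,q)$, we write $\Omega_a,W_a,H_a$ for the same objects with $\Im\zeta=-c_\alpha\tau(q)$.

\subsection{Bounds on edges}

An \emph{edge} $s\to s'$ splits a particle of $s$, of momentum $q$, into two \emph{children} of momenta $p,p'$, the three types not being all equal. Its matrix element is $A(s',s)$. The three particles are its \emph{legs}, and the one whose type differs from the other two is the \emph{odd leg}. Always $\kappa(s')\gtrsim\kappa(s)$, and
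\begin{equation}\label{e:odd}
W(s)\vee W(s')\gtrsim|\text{momentum of the odd leg}|\;.
\end{equation}
This is trivial if $\kappa(s')\ge c$. Otherwise $|\Omega(s')-\Omega(s)|$ is comparable to that momentum, because $c_1\ne c_2$.

Fix a large constant $C_0$. An edge is \emph{local} if $\kappa(s')\le C_0\kappa(s)$, and a \emph{jump} otherwise. The children of a jump are the two particles of largest momentum in $s'$, and $|p|\asymp|p'|\asymp\kappa(s')$.

For a given set of edges put $\CA(f,h)=\sum|A(s',s)|\,|f(s)|\,|h(s')|$. Suppose that $|q|\le r$ on this set and that, given $s$ and the split particle, $p$ takes at most $\mu M$ values. Let $\nu(s')$ be the number of pairs of particles of $s'$ which are the children of an edge of the set. The Cauchy--Schwarz inequality, applied to the sum of the terms $M^{-1/2}|q|\langle\partial_{\beta,p}\partial_{\gamma,p'}|h|,\partial_{\alpha,q}|f|\rangle$ restricted to the set, gives
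\begin{equation}\label{e:basic}
\CA(f,h)\lesssim\sqrt\mu\;\|S_r^{1/2}f\|\,\|\nu^{1/2}h\|\;.
\end{equation}
Here $|f|$ has coefficients $|f(s)|$. If the edges carry weights, the same holds with pairs counted with the squares of the weights.

An edge is \emph{rising} if $W(s')\ge W(s)$ and \emph{falling} otherwise. We let $[f,h]$ stand for $\|\Gamma^{1/2}f\|\,\|h\|_+$ for a set of rising edges, and for $\|f\|_+\|\Gamma^{1/2}h\|$ for a set of falling edges. In the rest of this section all states have $\kappa\ge e^{-2\ell}$ and degree $O(\bn)$, where $\ell\le\bn\le4N$.

\begin{lemma}\label{l:edges}
The following bounds hold for any set of edges of the indicated kind:
\begin{align}
\text{edges with }\kappa(s')\lesssim\rho,\ |q|\le r:&\quad\CA(f,h)\lesssim\bn^{3/4}\rho^{1/2}\|S_r^{1/2}f\|\,\|h\|\;,\label{e:crude}\\
\text{jumps with }\kappa(s')\gtrsim\rho:&\quad\CA(f,h)\lesssim\rho^{3/2-z}\|\Gamma^{1/2}f\|\,\|\Gamma^{1/2}h\|\;,\label{e:crudejump}\\
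\text{local edges with }\kappa(s')\asymp\rho:&\quad\CA(f,h)\lesssim\ell\,\bn\,\rho^{1-z/2}\,[f,h]\;,\label{e:local}\\
\text{jumps with }\kappa(s)\lesssim\rho:&\quad\CA(f,h)\lesssim\ell^2\big(\bn^{1/10}+\bn^{1/2}\rho^{1-z/2}\big)[f,h]\;.\label{e:jump}
\end{align}
In particular $\CA(f,h)\le\bn^C\|f\|_+\|h\|_+$ for the set of all edges.
\end{lemma}

\begin{proof}
If the larger child has size $x$, then $\mu\lesssim x$ and $\nu\lesssim\bn\min(\bn,\rho^2/x^2)$. Summing \eqref{e:basic} over dyadic $x$ gives \eqref{e:crude}. For jumps with $\kappa(s')\asymp x$ we have $\mu\lesssim x$ and $\nu\le1$, which gives \eqref{e:crudejump}.

Consider local edges with $W(s)\vee W(s')\asymp w$, and use \eqref{e:odd}. If the odd leg is a child, then $\mu\lesssim w$. If it is the split particle, we apply \eqref{e:crude} with $r\asymp w$ and $S_r\lesssim\min(\rho^2,\bn w^2)\le\bn^{1/2}\rho w$. In both cases $\CA(f,h)\lesssim\bn\rho\sqrt w\,\|f\|\|h\|$, and \eqref{e:local} follows.

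Consider jumps with $|q|\asymp r$ and $\kappa(s')\asymp x\gtrsim r$, and put $y=x^z/r$. For rising ones $W(s')\gtrsim r+x^z$, and for falling ones $W(s)\gtrsim r$. Using $1/z=z-1$ and $S_r\lesssim\bn r^2$, we get respectively
\begin{equation}\label{e:fine}
\CA(f,h)\lesssim\frac{y^{1/(2z)}}{(1+y)^{1/2}}\,r^{z/2-1}\|S_r^{1/2}f\|\,\|h\|_+\;,\qquad
\CA(f,h)\lesssim\bn^{1/2}r^{1-z/2}\,[f,h]\;.
\end{equation}
Since $S_r\lesssim(\bn r^2)^{1-z/2}\Gamma$, this proves \eqref{e:jump}.
\end{proof}

\begin{definition}
Let $\bn\le T\le e^{\sqrt\ell}$. An edge is a \emph{tree edge} if the split particle is its odd leg and
\[
\kappa(s)\le T^{-10}\;,\qquad W(s)\le T|q|^z\;,\qquad T^{-1}|q|\le|p-q/2|^z\le T|q|\;.
\]
It is a \emph{lattice edge} if $\kappa(s)>T^{-10}$ and all its legs have size at least $T^{-50}$. All other edges are \emph{weak}.
\end{definition}

A tree edge is a jump, and it satisfies
\begin{equation}\label{e:treeprop}
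\kappa(s)\le T^{1/z}|q|\;,\qquad\kappa(s)^{0.72}\lesssim|p|\lesssim T^{-5}\;,\qquad W(s)\lesssim T^{-5}|q|\;,\qquad W(s')\gtrsim|q|\;.
\end{equation}
In particular a state is the end of at most one tree edge, and a chain $s\to s'\to\cdots$ of tree edges has length $O(\log\ell)$.

\begin{lemma}\label{l:weak}
For the set of weak edges, $\CA(f,h)\le\bn^CT^{-1/10}\|f\|_+\|h\|_+$.
\end{lemma}

\begin{proof}
If $\kappa(s)>T^{-10}$, some leg is smaller than $T^{-50}$ and $W\gtrsim T^{-17}$ at both ends, so \eqref{e:basic} suffices. Let $\kappa(s)\le T^{-10}$. Local edges and falling jumps are covered by \eqref{e:local} and \eqref{e:fine}. A weak rising jump violates one of three conditions. If $W(s)>T|q|^z$, then $S_r\lesssim\bn T^{-1}r^{2-z}W$ in \eqref{e:fine}. If $p$ is outside its window, the factor depending on $y$ is $O(T^{-1/10})$. If the odd leg is a child, then $W(s')\gtrsim x$ by \eqref{e:odd}, and \eqref{e:basic} gives $\|S^{1/2}f\|\|h\|_+\le T^{-1}\|f\|_+\|h\|_+$.
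\end{proof}

\section{Analysis of the resolvent equation}\label{s:res}

We now state the results from which Theorem~\ref{t:main} follows. From here on $\Re\zeta\asymp|k|^z$. A state with total momentum $k$ and degree $O(N)$ has $\kappa\gtrsim|k|/\sqrt N$. On such states the bounds of the previous section apply, and $\Re\zeta+S\prec\Gamma$.

The first result says that $W$ gives the size of $\zeta-L$ on polynomials of moderate degree.

\begin{proposition}\label{p:apriori}
Every polynomial $f$ with total momentum $k$ and degree at most $3N$ satisfies
\begin{equation}\label{e:apriori}
\|(\zeta-L)f\|_-\prec\|f\|_+\prec\|(\zeta-L)f\|_-\;.
\end{equation}
If $\Omega(o)=0$ for the one-particle state $o=(\alpha,k)$, then also
\begin{equation}\label{e:apriori2}
\|f\|_+\prec\|S^{1/2}f\|+\|\one_{s\ne o}Hf\|_-\;.
\end{equation}
\end{proposition}

The second says that the resolvent is such a polynomial, up to a negligible error.

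\begin{proposition}\label{p:trunc}
Let $F$ have total momentum $k$, bounded degree and norm $1$, and let $\psi=(\zeta-L)^{-1}F$ and $\tilde\psi=\one_{n\le2N}\psi$. Then $\|(\zeta-L)\tilde\psi-F\|$ and $\|\psi-\tilde\psi\|$ are negligible.
\end{proposition}

For $o=(\alpha,k)$ and $\zeta=|k|^z-ic_\alpha\tau(k)$, define the \emph{self-energies} on the ring and on $\Z$ by
\begin{equation}\label{e:Sigma}
\frac1{|k|^z+\Sigma^M_\alpha(k)}=\big((\zeta-L)^{-1}e_o\big)(o)\;,\qquad\frac1{|k|^z+\Sigma_\alpha(k)}=\int_0^\infty e^{-\zeta t}C_\alpha(k,t)\,dt\;.
\end{equation}
The third result turns $e_o$ into an approximate eigenfunction by adding only particles of much larger momentum.

\begin{proposition}\label{p:dress}
With this $\zeta$, one has $|k|^z\prec\Re\Sigma^M_\alpha(k)\le|\Sigma^M_\alpha(k)|\prec|k|^z$. There is a polynomial $\chi_o$ with total momentum $k$ and degree at most $2N$, all of whose particles have size larger than $|k|^{0.9}$, such that
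\[
\|\chi_o\|_+\prec|k|^{z/2}\;,\qquad\|(S+H)(e_o+\chi_o)-\Sigma^M_\alpha(k)e_o\|_-\lesssim\eta|k|^{z/2}\;.
\]
\end{proposition}

\begin{theorem}\label{t:Sigma}
$\Sigma_\alpha(k)=\Lambda_\alpha(k)+o(|k|^z)$ as $k\to0$.
\end{theorem}

\section{The tree operator and a priori bounds}\label{s:tree}

Let $\CT$ be the part of $A_+$ given by tree edges, and set
\[
\BL(s)=\sum_{(\alpha,q)\in s}\Lambda_\alpha(q)\;,\qquad Z_+=i\Omega+\BL\;,\qquad Z_-=-\overline{Z_+}\;.
\]
Since $|\BL|\lesssim\Re\BL$, we have $W\lesssim|Z_\pm|\lesssim nW$. Let $\CH$ be a set of states such that $s'\in\CH$ whenever $s\in\CH$ and $s\to s'$ is a tree edge. Assume that $\kappa\ge e^{-2\ell}$ on its states of degree $O(\bn)$. In the next lemma all operators are compressed to $\CH$. We define
\[
\CM_\pm=(1+\CT^*Z_\pm^{-1})\,Z_\pm\,(1-Z_\pm^{-1}\CT)=Z_\pm-\CT+\CT^*-\CT^*Z_\pm^{-1}\CT\;.
\]

\begin{lemma}\label{l:tree}
One has $H=\CM_\pm+E_\pm+E'_\pm$, where $E_\pm$ and $E_\pm'$ change the degree by at most one and, in degrees $O(\bn)$,
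\[
\|E_\pm f\|_-\le\bn^CT^{-1/10}\|f\|_+\;,\qquad\|S^{-1/2}E'_\pm f\|\le T^C\|S^{1/2}f\|\;,\qquad\|\CM_\pm^{-1}f\|_+\le K\|f\|_-\;.
\]
Here $K=\bn^{C\log\ell}$ does not depend on $T$, and $\CM_\pm^{-1}$ raises the degree by $O(\log\ell)$.
\end{lemma}

\begin{proof}
The inverses of the two outer factors of $\CM_\pm$ are geometric sums with $O(\log\ell)$ terms. The statements on $\CM_\pm^{-1}$ thus follow from Lemma~\ref{l:edges}.

The operator $\CT^*Z_\pm^{-1}\CT$ is diagonal, since each state is the end of at most one tree edge. So $H-\CM_+$ consists of the weak edges, the lattice edges and the diagonal operator $\CT^*Z_+^{-1}\CT-\BL$. We put in $E'_+$ the lattice edges and the diagonal entries with $\kappa>T^{-10}$; its bound follows from \eqref{e:basic}. The rest is $E_+$. By Lemma~\ref{l:weak}, it remains to bound the diagonal entry at a state with $\kappa(s)\le T^{-10}$. This entry is a sum over the particles $(\alpha,q)$ of $s$.

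If $W(s)>T|q|^z$, the particle contributes $-\Lambda_\alpha(q)=O(W(s)/T)$. Otherwise, by \eqref{e:treeprop}, its tree edges satisfy
\[
Z_+(s')=\big(iv_\alpha q+2\lambda_\ba|p-q/2|^z\big)(1+O(T^{-1}))\;,\qquad|V(p,p')|^2=q^2(1+O(T^{-1}))\;.
\]
It contributes $2g_\alpha^2M^{-1}\sum_p|V(p,p')|^2/Z_+(s')-\Lambda_\alpha(q)$. The sum is a Riemann sum for \eqref{e:MCT}, and the part of the integral outside the window has relative size $O(T^{1/z-1})$. The contribution is therefore $O(T^{-1/3}|q|^z)$. The case of $Z_-$ follows by complex conjugation of the diagonal entries.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:apriori}]
The first inequality in \eqref{e:apriori} follows from Lemma~\ref{l:edges}. Let $\CH$ consist of all states with total momentum $k$, let $\bn=4N$, and let $T$ be a large power of $K$. From
\begin{equation}\label{e:rep}
f=\CM_\pm^{-1}(Hf-E_\pm f-E_\pm'f)
\end{equation}
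we get $\|f\|_+\prec\|S^{1/2}f\|+\|Hf\|_-$, the term with $E_\pm$ being absorbed. Together with $\Re\zeta+S\prec\Gamma$ and
\[
\|(\Re\zeta+S)^{1/2}f\|^2=\Re\langle f,(\zeta-L)f\rangle\le\|f\|_+\|(\zeta-L)f\|_-\;,
\]
this proves \eqref{e:apriori}.

For \eqref{e:apriori2}, evaluate \eqref{e:rep} at $o$, where $(\CM_\pm^{-1}e_o)(o)=1/Z_\pm(o)$. For both signs,
\[
|Z_\pm(o)f(o)-Hf(o)|\lesssim K|k|^{z/2}\big(\|\one_{s\ne o}Hf\|_-+\bn^CT^{-1/10}\|f\|_++T^C\|S^{1/2}f\|\big)\;.
\]
As $Z_+(o)-Z_-(o)=2\lambda_\alpha|k|^z$, the same bound holds for $|Hf(o)|$. We insert it in \eqref{e:rep} and absorb again.
\end{proof}

\section{Truncation of the chaos expansion}\label{s:trunc}

In this section we prove Proposition~\ref{p:trunc}. For $0\le j\le\ell^3$ let $I_j$ be the interval of degrees $[N+jN\ell^{-4},3N-jN\ell^{-4}]$. In these degrees $(\Re\zeta+S+H)\psi=0$. Put
\[
\CE_j=\|\one_{I_j}(\Re\zeta+S)^{1/2}\psi\|\;,\qquad Q_j=\|\one_{I_j}\Gamma^{1/2}\psi\|\;.
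\]
We will bound $Q_{j+1}$ by $\CE_j$ with a loss much smaller than any power of $N$, and then $\CE_{j+1}$ by $Q_j$ with a gain of a power of $N$.

\subsection{Amplitude bounds}

A \emph{cutoff} is a function $\theta$ supported in $[1/4,4]$ with $|\theta^{(i)}|\le\ell^{10(i+1)}(i!)^2$ for all $i\ge0$. Gevrey functions provide cutoffs which pass from $0$ to $1$ over a distance $c\ell^{-4}$, and a dyadic partition of unity $\sum_\rho\theta_1(S/\rho^2)=1$ with fixed $\theta_1\geq0$. Let $u_{\le r}$ be the part of the field with momenta of size at most $r$.

\begin{lemma}\label{l:amp}
Let $\phi=\theta_1(S/\rho^2)\theta_2(n/N)\psi$ with cutoffs $\theta_1,\theta_2$, and let $r\asymp\rho\ge e^{-2\ell}$. Up to a negligible error,
\begin{equation}\label{e:amp}
\E\Big[\|u_{\le r}\|_\infty^2\sum_{a=(\alpha,q)}q^2|\partial_a\phi|^2\Big]+\sum_{a=(\alpha,q),\,|q|\le r}\|[\partial_a,A]\phi\|^2\le\ell^C\rho^3\|\phi\|^2\;.
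\end{equation}
\end{lemma}

\begin{proof}
The semigroup of $L$ is Markovian and $F$ has bounded degree, so $\|\psi\|_{L^4}\lesssim e^{2\ell}$. The Ornstein--Uhlenbeck operators $e^{-S/\rho^2}$ and $e^{-n/N}$ also contract $L^4$. By Jackson's theorem with $\ell^3$ derivatives, $\theta_1(x)$ and $e^x\theta_2(x)$ are uniformly within $e^{-\ell^3}$ of polynomials in $e^{-x}$ of degree $\ell^C$. These polynomials are bounded by $\ell^C$ on $[0,1]$, so their coefficients are at most $\exp(\ell^C)$. By Mehler's formula, $\partial_ae^{-n/N}$ has norm $O(\sqrt N)$ on $L^2$ and on $L^4$. Hence $\partial_a\phi$ is within $e^{-\ell^3/2}$, in $L^2$, of a function with $L^4$ norm at most $\exp(\ell^C)$.

Each $u_{\le r}(x)$ is Gaussian with variance $O(\rho)$. For large $C'$, the event $\|u_{\le r}\|_\infty>\ell^{C'}\sqrt\rho$ is thus so unlikely that $\partial_a\phi$ has negligible $L^2$ norm on it. On polynomials of degree $O(N)$, multiplication by $\sum_x|u(x)|^2$ has norm at most $e^{C\ell}$. By Cauchy--Schwarz, this event contributes negligibly to the first term of \eqref{e:amp}. Its complement contributes at most $\ell^C\rho\|S^{1/2}\phi\|^2$.

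For the second term, we use that $A$ is a vector field:
\[
[\partial_{\beta,q},A]\phi=2M^{-1/2}\sum G_{\alpha\beta\gamma}V(q,p-q)\,\hat u_\gamma(p-q)\,\partial_{\alpha,p}\phi\;.
\]
Only $u_{\le Cr}$ enters. As a function of $q$, this is a finite sum of Fourier transforms of products of a translate of $u_{\le Cr}$ with a function whose Fourier coefficients have modulus $|d(p)\partial_{\alpha,p}\phi|$. Plancherel's identity reduces the bound to the first one.
\end{proof}

\subsection{Correctors}

In this subsection and the next one we use Lemma~\ref{l:tree} with $\bn=\ell^2$, so that $K=e^{C(\log\ell)^2}$, and with $T$ a large power of $K$. Fix $\rho\in[e^{-2\ell},K^{-20}]$. Choose $\rho_1\asymp\rho$ so that states with $\kappa\le2\rho$ contain only particles of size at most $\rho_1$. We call such particles \emph{slow} and the others \emph{fast}.

For a slow particle $a=(\alpha,q)$ with $q\ne0$, let $w_a=q^2\rho^{z-2}$. Let $\CH_a$ be the set of states with total momentum $q$ in which all particles have size larger than $2\rho_1$ and $W_a\ge c\rho$, with $c$ small.

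\begin{lemma}\label{l:corr}
There is a polynomial $\Xi_a=\Xi_a^0+\Xi_a^1$ of degree at most $\ell^2$, supported in $\CH_a$, with
\[
\|W_a^{1/2}\Xi^0_a\|\lesssim K\sqrt{w_a}\;,\qquad\|W_a^{1/2}\Xi^1_a\|\lesssim K^{-1}\sqrt{w_a}\;,\qquad\|S^{-1/2}\one_{\CH_a}H_a\Xi_a\|\le K^C\sqrt{w_a}\;.
\]
Moreover $A_+\Xi_a^0$ is supported in $\{W_a\ge c\rho\}$, and outside $\CH_a$ one has $A_+^*\Xi^0_a=b_ae_a$ with a positive number $b_a\asymp w_a$.
\end{lemma}

\begin{proof}
By \eqref{e:treeprop}, Lemma~\ref{l:tree} applies to $\CH_a$ and $H_a$. Let $J$ be the part of $A_+e_a$ on pairs of type $\ba$ with $\rho\le|p-q/2|^z\le2\rho$. On these pairs $\Re Z_+\asymp|Z_+|\asymp W_a\asymp\rho$, so $\|W_a^{-1/2}J\|^2\asymp q^2\rho^{1/z-1}=w_a$. Set
\[
\Xi_a=\chi_+-\chi_-\;,\qquad\chi_\pm=\sum_{0\le i<\ell}(-\CM_\pm^{-1}E_\pm)^i\CM_\pm^{-1}J\;,
\]
and let $\Xi_a^0$ be the contribution of $i=0$. We choose $T$ so that $\CM_\pm^{-1}E_\pm$ has norm at most $K^{-2}$, which gives the first two bounds. On $\CH_a$ we have $H_a\chi_\pm=J+E'_\pm\chi_\pm$, up to a remainder of relative size $K^{-\ell}$. The term $J$ cancels in the difference, which gives the third bound.

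We have $\CM_\pm^{-1}J=\sum_i(Z_\pm^{-1}\CT)^iZ_\pm^{-1}J$. Merging a pair from the term $i=0$ gives $e_a$, with total coefficient $b_a=2\sum|J|^2\Re Z_+^{-1}\asymp w_a$. The other states of $\Xi_a^0$ arise from these pairs by chains of tree edges. By \eqref{e:treeprop}, each edge of a chain splits one of the two particles created last, into much larger ones. Merging any two particles of such a state thus produces a momentum $\gtrsim\rho^{1/z}$, and the result lies in $\CH_a$. Finally $\Gamma\gtrsim\rho$ on the support of $\Xi_a^0$, hence also on that of $A_+\Xi_a^0$.
\end{proof}

\subsection{Enhanced dissipation}

\begin{lemma}\label{l:enh}
Up to a negligible error, $Q_{j+1}\le K_1\CE_j+\frac1{10}Q_j$, where $K_1=K^C$.
\end{lemma}

\begin{proof}
Let $\phi=\theta\psi$ with $\theta=\theta_1(S/\rho^2)\theta_2(n/N)\in[0,1]$. We take $\theta_2(n/N)$ equal to $1$ on $I_{j+1}$ and supported in $I_j$, at distance at least $2\ell^2$ from its ends. We claim that, up to a negligible error,
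\begin{equation}\label{e:block}
\rho^{z/2}\|\phi\|\le K^C\CE_j+\ell^CK^{-1}Q_j\;.
\end{equation}
The lemma follows by summing over dyadic $\rho\gtrsim|k|/\sqrt N$. For $\rho>K^{-20}$ the claim is trivial. Otherwise we test the equation for $\psi$ against
\[
\CC\phi=\sum_{a\text{ slow}}\Xi_a\diamond\partial_a\phi\;,
\]
where $\Xi_a=0$ if $a$ has zero momentum. The two factors depend on disjoint sets of modes, correctors with different momenta are orthogonal, and $\sum_aw_a\|\partial_a\phi\|^2\asymp\rho^z\|\phi\|^2$. By Lemma~\ref{l:corr} and the antisymmetry of $H$,
\begin{equation}\label{e:test}
|\langle\psi,H\CC\phi\rangle|=|\langle(\Re\zeta+S)\psi,\CC\phi\rangle|\le K^C\CE_j\,\rho^{z/2}\|\phi\|\;.
\end{equation}
Since $W_a\gtrsim\rho+\kappa^z$ on $\CH_a$, we also have
\begin{equation}\label{e:Xi}
\|\Xi_a\|^2\lesssim K^2\rho^{-1}w_a\;,\qquad\rho\,\|\kappa^{1-z/2}\Xi_a\|^2\lesssim K^2\rho^{2/z-1}w_a\le K^{-2}w_a\;.
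\end{equation}

By \eqref{e:gen},
\begin{equation}\label{e:expand}
H\CC\phi=\sum_a(H_a\Xi_a)\diamond\partial_a\phi+\mathrm{Abs}+\sum_a\Xi_a\diamond\big(\partial_aH\phi+[\partial_a,A]\phi\big)\;,
\end{equation}
where $\mathrm{Abs}$ is the part of $A_+^*\CC\phi$ in which a particle of $\Xi_a$ absorbs a slow particle. The terms $b_ae_a$ of $H_a\Xi_a$ contribute to $\langle\psi,H\CC\phi\rangle$ the amount
\[
\Big\langle\psi,\sum_ab_a\partial_a^*\partial_a\theta\psi\Big\rangle\gtrsim\rho^z\|\phi\|^2\;.
\]
The terms $\one_{\CH_a}H_a\Xi_a$ contribute at most the right-hand side of \eqref{e:test}. To prove \eqref{e:block}, we show that each remaining term $R$ of \eqref{e:expand} satisfies
\begin{equation}\label{e:goal}
\|\Gamma^{-1/2}R\|\le\ell^CK^{-1}\rho^{z/2}\|\phi\|+\ell^CK^{-2}Q_j
\end{equation}
up to a negligible error. There are five kinds of such terms.

\smallskip\noindent\emph{1. Terms of $H_a\Xi_a$ with all particles larger than $2\rho_1$ and $W_a<c\rho$.} They come from $\Xi^1_a$ only, along edges on which $W_a$ is larger at the end lying in $\CH_a$. So \eqref{e:local} and \eqref{e:jump} bound their $\|\Gamma^{-1/2}\cdot\|$ norm by $\ell^C\|W_a^{1/2}\Xi^1_a\|$, which gives \eqref{e:goal}.

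\smallskip\noindent\emph{2. Two particles of $\Xi_a^1$ merge into one of size at most $2\rho_1$.} The resulting states of \eqref{e:expand} have $S_{2\rho_1}\lesssim\rho^2$. They also have $\kappa\gtrsim\rho$: either a fast particle remains, or $S$ has the same value as on a state of $\phi$. Apply \eqref{e:basic} with the merging particles of dyadic size $x$, so that $\mu\lesssim x$, $\nu\le\ell^4$ and $W_a\gtrsim\rho+x^z$. This gives
\[
\|\Gamma^{-1/2}R\|\le\ell^CK^{-1}\rho^{z/2}\|\phi\|\cdot\rho^{1-z/2}\sum_x\Big(\frac x{\rho+x^z}\Big)^{1/2}\;,
\]
and the sum is $O(\rho^{z/2-1})$.

\smallskip\noindent\emph{3. A particle of $\Xi_a$ splits into two fast ones, one of size at most $2\rho_1$.} Here $\mu\lesssim\rho$, and \eqref{e:goal} follows from \eqref{e:basic} and the second bound of \eqref{e:Xi}.

\smallskip\noindent\emph{4. A particle of $\Xi_a$ emits or absorbs a slow particle.} By \eqref{e:cyc}, emission and absorption add up to
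\[
-\frac2{\sqrt M}\sum_a\sum_{|p'|\le\rho_1}\sum_{p,\alpha,\beta,\gamma}G_{\alpha\beta\gamma}\,\big(\partial^*_{\beta,p}\partial_{\alpha,p+p'}\Xi_a\big)\cdot\big(V(p,p')\,\hat u_\gamma(p')+V(p,-p-p')\,\partial_{\gamma,-p'}\big)\partial_a\phi\;.
\]
The first factor is fast and the second is slow. In the part containing $\hat u_\gamma$, condition on the slow field. The operator acting on the fast variables is then the second quantization of a finite combination of translations, $D$, and multiplication by $u_{\le\rho_1}$. It maps $f$ to a function of norm at most $\ell^C\|u_{\le\rho_1}\|_\infty\|S^{1/2}f\|$, and it changes $\kappa$ by a bounded factor. So Lemma~\ref{l:amp} and the second bound of \eqref{e:Xi} give \eqref{e:goal}.

In the other part $|V(p,-p-p')|\lesssim|p'|$. Cauchy--Schwarz over the $O(\rho M)$ values of $p'$ bounds its norm by $\ell^C\rho^{1/2}\|S_{\rho_1}^{1/2}\CC\phi\|\le\ell^CK\rho^{1+z/2}\|\phi\|$. Since $\Gamma\gtrsim\rho^z$ on its support and $\rho^{1-z/2}\le K^{-3}$, this gives \eqref{e:goal}.

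\smallskip\noindent\emph{5. The last sum of \eqref{e:expand}.} It has the form $R=\sum_a\Xi_a\diamond h_a$, where the states of $h_a$ contain at most two fast particles. A state of $R$ can thus be divided between the two factors in at most $\ell^C$ ways, and by \eqref{e:Xi}
\[
\|\Gamma^{-1/2}R\|^2\le\ell^CK^2\rho^{z-3}\sum_{a=(\alpha,q)\text{ slow}}q^2\|(\Gamma+\rho^z)^{-1/2}h_a\|^2\;.
\]
For $h_a=[\partial_a,A]\phi$, Lemma~\ref{l:amp} bounds this by $\ell^CK^2\rho^2\|\phi\|^2$, which suffices. For $h_a=\partial_aH\phi$, it is at most $\ell^CK^2\rho^{z-1}\|\Gamma^{-1/2}H\phi\|^2$, because $S_{\rho_1}\lesssim\rho^2$ on the support of $H\phi$. It is therefore enough to prove
\begin{equation}\label{e:onshell}
\|\Gamma^{-1/2}H\phi\|\lesssim\rho^{3/2-z}Q_j\;.
\end{equation}
We have $H\phi=-(\Re\zeta+S)\phi-[A,\theta]\psi$, and $\Re\zeta+S\lesssim\rho^{3/2}$ on the support of $\phi$. The jumps in the commutator are covered by \eqref{e:crudejump}. Along a local edge $|S(s')-S(s)|\lesssim|pp'|$, so
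\[
|\theta(s')-\theta(s)|\lesssim|pp'|\rho^{-2}+\ell^CN^{-1}\;.
\]
For the first weight we use \eqref{e:basic}, with $\mu\lesssim\rho$ and weighted number of pairs $\nu\lesssim S^2/\rho^4\lesssim1$. For the second we use \eqref{e:crude} with $\bn=4N$. Both give an operator norm $O(\rho^{3/2})$ between states with $\kappa\asymp\rho$, which proves \eqref{e:onshell}.
\end{proof}

\subsection{Proof of Proposition~\ref{p:trunc}}

Let $\rho_*=N^{-4}$, $m=\min(1,(\rho_*/\kappa)^{2-z})$ and $Y_j=\|\one_{I_j}(m|\Omega|)^{1/2}\psi\|$. Let $\Phi_j$ be the sum $\CA(\psi,\psi)$ over the edges with both degrees in $I_j$, local edges being weighted by $m(s)$. We apply Lemma~\ref{l:edges} with $\bn=4N$: the bound \eqref{e:local} to local edges, \eqref{e:jump} to jumps with $\kappa(s')\le\rho_*$, and \eqref{e:crudejump} to the other jumps. As $N\rho_*^{1-z/2}\le N^{1/4}$ and $\rho_*^{3/2-z}\le N^{0.473}$, we find
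\[
\Phi_j\le\ell^C\big(N^{1/4}Q_jY_j+N^{1/2}Q_j^2\big)\;.
\]
Testing the equation against $\one_{I_{j+1}}m\sgn(\Omega)\psi$ and taking imaginary parts gives $Y_{j+1}^2\lesssim\Phi_j$. Hence
\begin{equation}\label{e:Y}
Y_{j+1}\le\tfrac1{10}Y_j+\ell^CN^{1/4}Q_j\;.
\end{equation}

Next we test against $\theta_2(n/N)\psi$, with $\theta_2$ as in Lemma~\ref{l:enh}, and take real parts. With $g(n)=\theta_2((n+1)/N)-\theta_2(n/N)$ and $\psi_\rho=\theta_1(S/\rho^2)\psi$,
\[
\CE_{j+1}^2\le\sum_{\rho,\rho'}\Re\langle\psi_{\rho'},A_+g\psi_\rho\rangle\;.
\]
Call $(\rho,\rho')$ \emph{close} if both are at least $\rho_*$ and their ratio lies between $1/C$ and $C$, for a large constant $C$. The other pairs involve only jumps and local edges with $m\asymp1$, so they contribute at most $\ell^CN^{-1}\Phi_j$. The set of close pairs is symmetric, so its contribution equals
\[
\frac12\sum_{\text{close}}\Re\big\langle\psi_{\rho'},(A_++A_+^*)g\psi_\rho+[g,A_+^*]\psi_\rho\big\rangle\;.
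\]
By \eqref{e:crude}, each commutator term is at most $\ell^CN^{-5/4}\rho^{3/2-z}Q_j^2$. In the other term, $Ng$ is a cutoff in $n/N$, and we may insert in the left factor a cutoff supported in $I_j$. Now $A_++A_+^*=[n,A]$, and by antisymmetry
\[
\langle\phi',[n,A]\phi\rangle=\sum_a\langle\partial_a\phi',[\partial_a,A]\phi\rangle+\langle[\partial_a,A]\phi',\partial_a\phi\rangle\;.
\]
By Lemma~\ref{l:amp}, this term is at most $\ell^CN^{-1/2}\rho^{3/2-z}Q_j^2$. Altogether, up to a negligible error,
\begin{equation}\label{e:E}
\CE_{j+1}^2\le\ell^C\big(N^{-3/4}Q_jY_j+N^{-0.027}Q_j^2\big)\;.
\end{equation}

Let $U_j=Q_j+N^{-1/3}Y_j+10K_1\CE_j$. Since $K_1=N^{o(1)}$, Lemma~\ref{l:enh}, \eqref{e:Y} and \eqref{e:E} give $U_{j+1}\le U_j/2$ up to a negligible error. Also $U_0\le e^{C\ell}$. After $\lfloor\ell^3\rfloor$ steps we find that $\psi$ is negligible in degrees $2N$ and $2N+1$. Only these degrees enter $(\zeta-L)\tilde\psi-F$, which is therefore negligible by \eqref{e:basic}. Applying the resolvent, whose norm is at most $1/\Re\zeta$, gives the bound on $\psi-\tilde\psi$. \qed

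\section{The mode-coupling equation}\label{s:mct}

From now on the classification of edges refers to $T=e^{\sqrt\ell}$ and $\bn=4N$. By Lemma~\ref{l:weak}, the weak edges then have norm $O(\eta)$ from $\|\cdot\|_+$ to $\|\cdot\|_-$.

\subsection{Dressed particles: proof of Proposition~\ref{p:dress}}

Consider the unoriented graph formed by the tree and lattice edges between states of degree at most $3N$.

\begin{lemma}\label{l:count}
A state $s\ne o$ which contains a particle of size at most $|k|^{0.9}$ is at distance at least $e^{c\sqrt\ell}$ from $o=(\alpha,k)$.
\end{lemma}

\begin{proof}
Fix a self-avoiding path from $o$ to $s$. For $|k|^{0.9}\le x\le|k|^{0.75}$, call a particle \emph{small} if its size is at most $x$, and a state \emph{small} if all its particles are. Legs of lattice edges are not small, and by \eqref{e:treeprop} neither are children of tree edges. So the multiset of small particles changes only along tree edges which split a small particle. We call such an edge a \emph{crossing} if the state being split is not small. Let $v(x)$ be the number of small states on the path.

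Between two consecutive small states $s_1,s_2$ of the path there is a crossing. Indeed, the path leaves $s_1$ by splitting a particle $a_1$, and enters $s_2$ by merging two particles into some $a_2$. Without a crossing, $s_1$ and $s_2$ agree apart from $a_1$ and $a_2$, which therefore have the same momentum $q$. By \eqref{e:treeprop}, $|\Omega(s_1)-\Omega(s_2)|\lesssim T^{-5}|q|$, so they also have the same type. Then $s_1=s_2$, which is excluded. Moreover the path has at least one crossing, since otherwise no state after $o$ would contain a small particle.

By \eqref{e:treeprop}, the state being split at a crossing has all its particles of size at most $Tx$. Each state lies on at most two edges of the path. Therefore
\[
v(Tx)\ge v(x)+\tfrac12\max(1,v(x)-1)\;.
\]
This can be iterated $c\ell/\log T=c\sqrt\ell$ times, so the path visits at least $e^{c\sqrt\ell}$ states.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:dress}]
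Let $\psi=(\zeta-L)^{-1}e_o$ and $\Sigma=\Sigma_\alpha^M(k)$. The equation at $o$ gives $\|\psi\|\gtrsim1$, so $\Re\psi(o)\ge\Re\zeta\,\|\psi\|^2\gtrsim|k|^z$. Put $f=\tilde\psi/\psi(o)$. We omit negligible errors. By Proposition~\ref{p:trunc}, $(\zeta-L)f=(|k|^z+\Sigma)e_o$. Pairing with $f$ yields
\[
\|S^{1/2}f\|^2+|k|^z\|\one_{s\ne o}f\|^2=\Re\Sigma\;.
\]
By \eqref{e:apriori2}, $|k|^z\lesssim\|f\|_+^2\prec\Re\Sigma$. By the first inequality in \eqref{e:apriori}, $|\Sigma|\prec|k|^{z/2}\|f\|_+$. These two facts give the bounds on $\Sigma$, and $\|f\|_+\prec|k|^{z/2}$.

Let $\Theta(s)=\min(1,e^{-c\sqrt\ell}\operatorname{dist}(o,s))$, with $c$ as in Lemma~\ref{l:count}. Since $\Theta(o)=0$, we have $(\zeta-L)\Theta f=-[A,\Theta]f$. The function $\Theta$ changes by at most $e^{-c\sqrt\ell}$ along tree and lattice edges, and by at most $1$ along weak ones. Lemmas~\ref{l:edges} and~\ref{l:weak} and \eqref{e:apriori} give $\|\Theta f\|_+\lesssim\eta|k|^{z/2}$.

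Let $\chi_o$ be the part of $f$ on states whose particles all have size larger than $|k|^{0.9}$. By Lemma~\ref{l:count}, $\|f-e_o-\chi_o\|_+\le\|\Theta f\|_+$. Also $\Re\zeta\,\|\chi_o\|_-\lesssim|k|^{0.1z}\|\chi_o\|_+$. The first inequality in \eqref{e:apriori} completes the proof.
\end{proof}

\subsection{Several particles}

We now take $M\asymp|k|^{-20}$, and put $\BS(s)=\sum_{(\alpha,q)\in s}\Sigma^M_\alpha(q)$.

\begin{lemma}\label{l:many}
Let $|k|\lesssim x\le|k|^{1/2}$. Let $F$ have bounded degree and total momentum $k$. Assume that all its particles have size in $[x,x^{0.95}]$ and that $|\Omega|\lesssim x^{3/2}$ on its support. Then $\CD F=\sum_a\chi_a\diamond\partial_aF$ satisfies $\|\CD F\|\lesssim\eta\|F\|$ and
\[
\big\|(\zeta-L)(F+\CD F)-(\Re\zeta+i\Omega+\BS)F-A_+^*F\big\|_-\lesssim\eta\|F\|_+\;.
\]
\end{lemma}

\begin{proof}
Proposition~\ref{p:dress} applies to every particle $a=(\alpha,q)$ of $F$, with $\log(1/|q|)\asymp\ell$. Let $r_a$ be the remainder estimated there. The particles of $\chi_a$ are larger than $x^{0.9}$, hence much larger than those of $F$. On a state of $\chi_a\diamond\partial_aF$ we have $\Gamma\gtrsim x^{0.9z}\gg x^{3/2}$, so $W$ is comparable to the value of $W_a$ on the first factor. Thus $\|\CD F\|_+\prec\|\Gamma^{1/2}F\|$, which also gives the bound on $\|\CD F\|$.

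By \eqref{e:gen}, the expression to be estimated equals
\[
\sum_ar_a\diamond\partial_aF+\sum_a\chi_a\diamond\big((\Re\zeta+S)\partial_aF+i\partial_a\Omega F\big)-A'\CD F\;,
\]
where $A'$ is the part of $A$ which splits or merges a particle of $\partial_aF$. The edges of $A'$ have a leg of size at most $x^{0.95}$, while a particle larger than $x^{0.9}$ is present. They are neither lattice nor tree edges, so $\|A'\CD F\|_-\lesssim\eta\|F\|_+$. The norm of the second sum is $\prec x^{3/2-0.9z}\|F\|_+$.

In the first sum, a state can be divided between the two factors in $N^C\prec1$ ways. Consider a state $s'$ made of a state $s''$ of $r_a$ and of a state $s$ of $F$ without $a$. Then $W_a(s'')\le W(s')+|\Omega(s)|$ and $|q|^z\prec W(s')$, so that
\[
W(s')^{-1}\prec W_a(s'')^{-1}\,|q|^{-z}\,W(s)\;.
\]
The bound on $r_a$ now gives the result.
\end{proof}

\subsection{Proof of Theorem~\ref{t:Sigma}}

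By Lemma~\ref{l:speed}, the integral in \eqref{e:Sigma} has derivative $\prec|k|^{-5z/2}$ in $k$, and at momenta of the ring it differs negligibly from its version on the ring. So Proposition~\ref{p:dress} implies, for all small real $q$ and for $|q'-q|\le|q|/2$,
\begin{equation}\label{e:rough}
|q|^z\prec\Re\Sigma_\alpha(q)\le|\Sigma_\alpha(q)|\prec|q|^z\;,\qquad|\Sigma_\alpha(q)-\Sigma_\alpha(q')|\prec|q|^{-z/2}|q-q'|\;.
\end{equation}
Moreover $\Sigma_\alpha^M-\Sigma_\alpha$ is negligible, and $\Sigma_\alpha(-q)=\overline{\Sigma_\alpha(q)}$. Let $I(k)=\{p:|k|^{0.63}\le|p|\le|k|^{0.6}\}$.

\medskip\noindent\emph{Step 1: a closed equation.} Take $o$ and $\zeta$ as in \eqref{e:Sigma}. For a pair $s$ of type $\ba$ with both momenta in $I(k)$, let
\[
F(s)=\frac{A(s,o)}{\Re\zeta+i\Omega(s)+\BS(s)}\;,
\]
and let $F=0$ elsewhere. By \eqref{e:rough}, $W(s)$ is $\prec$ the modulus of the denominator, so $\|F\|_+\prec|k|^{z/2}$. The edges from $o$ to states outside the support of $F$ are weak. Also $A_+^*F=he_o$ with $h=\sum_s\overline{A(s,o)}F(s)$. Lemma~\ref{l:many} with $x=|k|^{0.63}$ gives
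\[
\|(\zeta-L)(e_o+F+\CD F)-(|k|^z+h)e_o\|_-\lesssim\eta|k|^{z/2}\;.
\]
We apply \eqref{e:apriori} to $e_o+F+\CD F-(|k|^z+h)\tilde\psi$, where $\psi=(\zeta-L)^{-1}e_o$, and read off the coefficient of $e_o$. This shows that $\Sigma^M_\alpha(k)=h+O(\eta|k|^z)$. By \eqref{e:rough} we can replace the sum by an integral and let $k$ be real:
\begin{equation}\label{e:rec}
\Sigma_\alpha(k)=\frac{g_\alpha^2k^2}\pi\int_{I(k)}\frac{dp}{iv_\alpha k+\Sigma_\ba(p)+\Sigma_\ba(k-p)}+O(\eta|k|^z)\;.
\end{equation}
The integrand is $\prec(|k|+|p|^z)^{-1}$. Changing the endpoints of $I(k)$ by bounded factors therefore affects only the error term.

\medskip\noindent\emph{Step 2: the rate of a pair is real.} Let $p\in I(k)$, and write \eqref{e:rec} at the momenta $p$ and $p-k$. The integration variable $p'$ satisfies $|p'|\gtrsim|k|^{0.397}$. By \eqref{e:rough}, the relative difference of the two integrands is $\prec|k|\,|p'|^{-3z/2}\lesssim|k|^{0.03}$. Hence $\Sigma_\ba(p-k)=\Sigma_\ba(p)+O(\eta|p|^z)$. With $\gamma_\alpha=\Re\Sigma_\alpha$, equation \eqref{e:rec} becomes
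\begin{equation}\label{e:rec2}
\Sigma_\alpha(k)=\frac{g_\alpha^2k^2}\pi\int_{I(k)}\frac{dp}{iv_\alpha k+2\gamma_\ba(p)}+O(\eta|k|^z)\;.
\end{equation}
Taking real parts shows that $\gamma_\alpha(k')\asymp\gamma_\alpha(k)$ whenever $k'\asymp k$.

\medskip\noindent\emph{Step 3: contraction.} For $k,p>0$, write $\gamma_\alpha(k)=\lambda_\alpha k^ze^{y_\alpha(k)}$ and change variables to $w=\log(2\lambda_\ba p^z/|v_\alpha k|)$. Dividing the real part of \eqref{e:rec2} by that of \eqref{e:MCT}, we obtain
\begin{equation}\label{e:y}
e^{y_\alpha(k)}=(1+o(1))\,\frac{\int e^{w/z}\sech(w+y_\ba(p))\,dw}{\int_\R e^{w/z}\sech w\,dw}\;.
\end{equation}
The upper integral runs over an interval containing $[-c\ell,c\ell]$. On it $|y_\ba|$ has a supremum $Y\lesssim(\log\ell)^4$, by \eqref{e:rough}.

This integral is at most $2\int e^{w/z}\min(1,e^{Y-w})\,dw\lesssim e^{Y/z}$. The function $w+y_\ba(p)$ changes sign, and by Step~2 it has bounded oscillation on unit intervals. It is thus $O(1)$ on some unit interval, on which $w\ge-Y-C$. So the integral is also $\gtrsim e^{-Y/z}$. We conclude that
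\[
|y_\alpha(k)|\le z^{-1}\sup_{I(k)}|y_\ba|+C\;.
\]
Since $z>1$, induction over scales shows that $y_1$ and $y_2$ are bounded near $0$.

Finally, let $Y_\infty=\limsup_{k\to0}\max_\alpha|y_\alpha(k)|$. For $|y|\le Y$ we have
\[
|\log\sech(w+y)-\log\sech w|\le Y\tanh(|w|+Y)\;.
\]
By \eqref{e:y}, all limit points of $e^{y_\alpha}$ lie between the averages of $\exp(\pm Y_\infty\tanh(|w|+Y_\infty))$ under the probability density proportional to $e^{w/z}\sech w$. If $Y_\infty>0$, these averages lie strictly between $e^{-Y_\infty}$ and $e^{Y_\infty}$, a contradiction. So $y_\alpha(k)\to0$. Dominated convergence in \eqref{e:rec2}, together with \eqref{e:MCT}, proves the theorem. \qed

\section{Convergence of the rescaled solutions}\label{s:conv}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:speed} we may work on a ring with $M\asymp\eps^{-20}$. Fix $\alpha$, a degree, and $\delta>0$. Consider the polynomials $F$ of that degree, with only particles of type $\alpha$ and with a total momentum $k$, such that $|k|$ and the sizes of all particles lie in $[\delta\eps,\eps/\delta]$. All estimates below are uniform in this class.

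Put $\tilde L=L+ic_\alpha k$ and $\zeta=\eps^z-ic_\alpha k$. On the support of $F$ we have $\Omega=O(\eps^3)$ and $W\asymp\eps^z$. By \eqref{e:treeprop}, the edges contributing to $A_+^*F$ are weak. Let $F'=(\eps^z+i\Omega+\BS)F$. Lemma~\ref{l:many} with $x=\delta\eps$ gives
\[
\|(\zeta-L)(F+\CD F)-F'\|_-\lesssim\eta\,\eps^{z/2}\|F\|\;.
\]
We truncate $(\zeta-L)^{-1}F'$ by Proposition~\ref{p:trunc}, and compare it with $F+\CD F$ by \eqref{e:apriori}. Since $\eps^z\prec W$ and $\|\CD F\|\lesssim\eta\|F\|$, we get $\|(\zeta-L)^{-1}F'-F\|\lesssim\eta\|F\|$. The resolvent has norm at most $\eps^{-z}$, so Theorem~\ref{t:Sigma} yields
\begin{equation}\label{e:resconv}
\|(\eps^z-\tilde L)^{-1}(\eps^z+\BL)F-F\|=o(\|F\|)\;.
\end{equation}

Let $F_t=e^{-t\BL}F$ and $\Psi_t=(\eps^z-\tilde L)^{-1}(\eps^z+\BL)F_t$. By \eqref{e:resconv}, applied to $F_t$ and to $\BL F_t$, we have $\|\Psi_t-F_t\|=o(\|F\|)$. For the same reason, $\partial_t\Psi_t$ and $\tilde L\Psi_t$ both equal $-\BL F_t$ up to $o(\eps^z\|F\|)$. As $e^{t\tilde L}$ is a contraction, Duhamel's formula gives, for every $t_0$,
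\begin{equation}\label{e:semigroup}
\sup_{t\le t_0\eps^{-z}}\|e^{t\tilde L}F-e^{-t\BL}F\|=o(\|F\|)\;.
\end{equation}
In degree one this proves the first statement, since by Lemma~\ref{l:speed} a real momentum can be replaced by the nearest momentum of the ring.

For the second statement, note that the subspaces with different total momenta are orthogonal and invariant, so \eqref{e:semigroup} can be summed over $k$. Consider a Wick monomial in finitely many variables $X_\alpha^\eps(0,\varphi_i)$. Its part where the total momentum or some particle has size outside $[\delta\eps,\eps/\delta]$ has a norm which vanishes as $\eps\to0$ and then $\delta\to0$. The moving frame in the definition of $X^\eps_\alpha$ supplies the phase that turns $e^{tL}$ into $e^{t\tilde L}$, up to a vanishing error by Poisson summation.

It follows that the conditional expectation of a Wick monomial in the $X^\eps_\alpha(t+t',\varphi_i)$, given the process up to time $\eps^{-z}t$, is close in $L^2$ to the same Wick monomial at time $t$, with each $\hat\varphi_i$ multiplied by $\exp(-t'\overline{\Lambda_\alpha})$. This is the transition rule of $X_\alpha$. The new test functions can be approximated in $L^2(\R)$ by elements of $C_c^\infty$. At a fixed time $X^\eps_\alpha$ is Gaussian and converges to white noise. By the Markov property, H\"older's inequality and induction on the number of times, all joint moments of $X^\eps_\alpha$ converge to those of $X_\alpha$. A Gaussian law is determined by its moments, so the proof is complete.
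\end{proof}

\appendix
\section{Finite speed of propagation}\label{s:app}

Take i.i.d.\ standard Gaussian initial data and independent noises on $\Z$. Let $u^M$ be the solution on the ring built from those in $(-M/2,M/2]$, and let $C^M_\alpha$ be its correlation function.

\begin{lemma}\label{l:speed}
As $M\to\infty$, $u^M$ converges to a stationary solution $u$ of \eqref{e:model} on $\Z$. For $t,|x|\le M^{1/2}$, both $\|u^M(t,x)-u(t,x)\|_{L^2}$ and $|C^M_\alpha(k,t)-C_\alpha(k,t)|$ are $O(\exp(-M^{1/3}))$. Moreover
\[
|C_\alpha(k,t)|\le1\;,\qquad|\partial_kC_\alpha(k,t)|\lesssim\big((1+t)\log(2+t)\big)^{3/2}\;.
\]
\end{lemma}

\begin{proof}
The drift is quadratic in variables that are Gaussian at each time. So the equation and Jensen's inequality show that $\sup_{t\le1}|u^M(t,x)|$ has an exponential tail, uniformly in $M$.

Let $u',u''$ be two stationary solutions on rings, with the same data and noises in $[-R,R]$, and put $a=cR/(1+t)$. We may assume $a\ge1$. Outside an event of probability $O((1+t)Re^{-ca})$, both are bounded by $a$ on $[0,t]\times[-R,R]$. There the drift has finite range and Lipschitz constant $Ca$. Iterating the integral equation for the difference $j\asymp R$ times bounds it at the origin by $2a(Cat)^j/j!\le2^{1-j}a$. Hence
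\[
\Big\|\sup_{t'\le t}|u'(t',0)-u''(t',0)|\Big\|_{L^2}\lesssim(1+t)R\,e^{-cR/(1+t)}\;.
\]
This gives the convergence of $u^M$ and its rate. Resampling the initial value at one site shows that $|\E[u_\alpha(t,x)u_\alpha(0,0)]|$ satisfies the same bound with $R\asymp|x|$. The comparison of $C^M_\alpha$ and $C_\alpha$ follows, and with it $|C_\alpha|\le1$.

Finally, $\sum_x|\E[u_\alpha(t,x)u_\alpha(0,0)]|^2\le1$ by Bessel's inequality. We use this with Cauchy--Schwarz for $|x|\le C(1+t)\log(2+t)$, and the exponential bound for larger $|x|$, to estimate $\partial_kC_\alpha$.
\end{proof}

\end{document}
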